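# The complexity of isomorphism for locally compact and for Roelcke precompact Polish groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that topological isomorphism of arbitrary locally compact Polish groups is Borel bireducible with isomorphism of countable graphs. In contrast, isomorphism of Roelcke precompact Polish groups is a complete orbit equivalence relation. The first proof extends the coset structure of Kechris, Nies and Tent beyond totally disconnected groups. The second encodes a Banach space in the coarser group topologies of a Polish group.

## 1. Introduction

Let $\mathbb G$ be the isometry group of the Urysohn space. Every Polish group is isomorphic to a closed subgroup of $\mathbb G$ [U1], and these subgroups form a standard Borel space under the Effros structure. The locally compact groups form a Borel subset. So do the *Roelcke precompact* groups, meaning those $G$ such that every identity neighbourhood $V$ satisfies $G=VFV$ for some finite $F$ [RZ]. Isomorphism of groups always means topological isomorphism.

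Write $\mathsf{GI}$ for isomorphism of countable graphs, and $\mathsf E_{\rm grp}$ for the complete orbit equivalence relation of Polish group actions. By Hjorth's turbulence theory [Hj], $\mathsf{GI}$ is strictly below $\mathsf E_{\rm grp}$ in Borel reducibility.

### Previous results

- Kechris, Nies and Tent [KNT] studied closed subgroups of $S_\infty$. Among these, they proved that isomorphism of compact, of locally compact, and of Roelcke precompact groups is in each case bireducible with $\mathsf{GI}$. Rosendal and Zielinski [RZ] obtained the upper bounds independently.
- For arbitrary locally compact or Roelcke precompact Polish groups, Rosendal and Zielinski [RZ] proved that isomorphism is Borel reducible to $\mathsf E_{\rm grp}$.
- Isomorphism of all Polish groups is a universal analytic equivalence relation [FLR]. Following [GNP], this is now known even for procountable groups, by work of Gao, He, Nies and Paolini (see [GP, §1]) and of Dai, Deng, Shi, Wu and Yang [DDSWY].

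Thus the two relations considered by Rosendal and Zielinski lie between $\mathsf{GI}$ and $\mathsf E_{\rm grp}$. To my knowledge these were the best known bounds. We determine both relations.

### New results

**Theorem A.** *Isomorphism of locally compact Polish groups is classifiable by countable structures. Hence it is Borel bireducible with $\mathsf{GI}$.*

The same then holds for any subclass to which $\mathsf{GI}$ reduces. Examples are the compact metrizable groups, the second countable Lie groups (which include the countable discrete groups), and the compact connected metrizable groups (by [PS] and Pontryagin duality).

**Theorem B.** *Isomorphism of Roelcke precompact Polish groups is Borel bireducible with $\mathsf E_{\rm grp}$. In particular, it is not classifiable by countable structures.*

### Method

The key idea of [KNT] is to find a canonical countable family of small subgroups, and to recover the group from their cosets and the relation $AB\subseteq C$. A general locally compact group has too few open subgroups for this. We use instead the compact subgroups supplied by the Gleason–Yamabe theorem. They form a canonical countable family, but their coset spaces are manifolds. The main task is to select countably many points from these manifolds, in a Borel way and canonically up to automorphisms of the group.

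The invariants in Lemma 4 follow Gromov's classification of compact metric spaces. The selection is in the spirit of the countable section theorems of [K1, HMT]. Malicki [Ma] has related results on *isometric* isomorphism of locally compact metric structures, which we do not use. Note that already $\mathbb R$ has no compatible metric invariant under its automorphisms.

Theorem B uses a bounded version of Doucha's Urysohn space with a universal Lipschitz map [D]. Proposition 9 is inspired by Uspenskij's proof that the isometry group of the Urysohn sphere is minimal [U2].

## 2. Borel tools

Let $X$ be standard Borel and $Y$ Polish. A *$\sigma$-compact family* is a Borel set $B\subseteq X\times Y$ all of whose sections $B_x$ are $\sigma$-compact.

**(B1)** The projection of such a $B$ to $X$ is Borel, and there are Borel functions listing a dense sequence in each nonempty $B_x$.

This is the Arsenin–Kunugui theorem [K2, 18.18], applied to $B\cap(X\times O)$ for basic open sets $O$. Thus an existential quantifier preserves Borelness whenever its set of witnesses is always $\sigma$-compact. In particular, the sectionwise image of $B$ under a Borel map that is continuous on each section is again a $\sigma$-compact family.

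**(B2)** The covering dimension of $B_x$ is a Borel function of $x$.

Indeed, by Saint Raymond's theorem [K2, 35.46], $B$ is a countable union of Borel sets $B_n$ with compact sections. By (B1), the maps $x\mapsto(B_n)_x$ into the hyperspace of compact sets are Borel. The compact sets of dimension at most $k$ form a $G_\delta$ set. Finally, $\dim B_x=\sup_n\dim(B_n)_x$ by the countable closed sum theorem.

Let $\mathcal H$ be the Polish space of nonempty compact subsets of $\mathbb G$. Multiplication of sets is continuous on $\mathcal H$.

## 3. The coset space of a locally compact group

In Sections 3–5, $G$ and $H$ are locally compact closed subgroups of $\mathbb G$. We use two forms of the Gleason–Yamabe theorem [T].

- A locally compact group with an identity neighbourhood containing no nontrivial subgroup is a Lie group.
- Every identity neighbourhood of $G$ contains a compact subgroup $K$ that is normal in some open subgroup $G'$, with $G'/K$ a Lie group.

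Let $\mathcal K(G)$ be the set of compact subgroups $K$ such that the normalizer $N_G(K)$ is open and $N_G(K)/K$ is a Lie group. Every identity neighbourhood contains a member of $\mathcal K(G)$. For totally disconnected $G$, these are the compact open subgroups used in [KNT].

**Lemma 1.** *A compact subgroup $K$ belongs to $\mathcal K(G)$ if and only if it is the largest subgroup contained in some open $V\subseteq G$. The family $\mathcal K(G)$ is countable, is closed under conjugation and finite intersections, and can be enumerated by Borel functions of $G$.*

*Proof.* If $K\in\mathcal K(G)$, take for $V$ the preimage of an open identity neighbourhood of $N_G(K)/K$ containing no nontrivial subgroup.

Conversely, let $V$ be given. By compactness, $gKg^{-1}\subseteq V$ for all $g$ in a symmetric identity neighbourhood. For these $g$ we have $gKg^{-1}\subseteq K$, so $N_G(K)$ is open. Choose an identity neighbourhood $O\subseteq N_G(K)$ with $OK\subseteq V$. Its image in $N_G(K)/K$ contains no nontrivial subgroup, so this quotient is a Lie group.

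The closure properties follow from this characterization.

Let $\mathcal V$ be the countable set of finite unions of basic open subsets of $\mathbb G$. By compactness and regularity, a compact subgroup $K\le G$ belongs to $\mathcal K(G)$ exactly when some $V\in\mathcal V$ satisfies
$$K\subseteq V\quad\text{and}\quad\neg\exists g\in G\setminus K\ \ \forall n\in\mathbb Z\ \ (g^n\in\overline V).$$
The set $V$ determines $K$, so $\mathcal K(G)$ is countable. The condition is Borel in $(G,K)$ by (B1). The Lusin–Novikov theorem [K2, 18.10] gives the enumeration. ∎

Define the topological sum
$$M(G)=\bigsqcup_{K\in\mathcal K(G)}G/K,$$
with the closed ternary relation $R(A,B,C)\iff AB\subseteq C$. On each $G/K$, the quotient topology agrees with the topology inherited from $\mathcal H$. A bijection is said to *preserve* a relation if it does so in both directions.

**Lemma 2.** *Every homeomorphism $\theta:M(G)\to M(H)$ preserving $R$ is induced by an isomorphism $G\to H$.*

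*Proof.* As in [KNT], several notions can be expressed using $R$.

- A coset $A$ is a subgroup iff $AA\subseteq A$.
- We have $A\subseteq B$ iff $AK\subseteq B$ for some $K\in\mathcal K(G)$.
- $A$ is a left coset of $K$ iff $K$ is the largest member of $\mathcal K(G)$ with $AK\subseteq A$.

So $\theta$ preserves these notions.

For $g\in G$, the sets $\theta(gK)$ form a downward directed family of compact sets, and $\theta(gK)$ is a left coset of $\theta(K)$. Since $\bigcap\mathcal K(H)=\{1\}$, their intersection is a single point $\varphi(g)$. Thus
$$\theta(gK)=\varphi(g)\theta(K).$$
The same construction for $\theta^{-1}$ gives the inverse of $\varphi$.

The identity $(g\cdot hKh^{-1})(hK)=ghK$ gives $\varphi(g)\varphi(h)\in\theta(ghK)$ for every $K$. So $\varphi$ is a homomorphism.

If $g_n\to1$, then $\varphi(g_n)\theta(K)\to\theta(K)$ for every $K$. Hence $\varphi(g_n)$ is eventually in $O\,\theta(K)$, for every identity neighbourhood $O$ of $H$. These sets form a neighbourhood basis at $1$, so $\varphi$ is continuous. By symmetry, so is $\varphi^{-1}$. ∎

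## 4. Frames and types

Call the connected components of $M(G)$ *pieces*. For a piece $Q\subseteq G/K$, let $L_Q$ be the identity component of $N_G(K)/K$. Then $Q=CL_Q$ for any $C\in Q$, and $L_Q$ acts simply transitively on $Q$ by right multiplication. Pieces are open, there are countably many of them, and $L_Q$ is itself a piece.

A *framed coset* in $Q$ is a pair $(C,e)$, where $C\in Q$ and $e$ is an ordered basis of the Lie algebra of $L_Q$. The basis is empty in dimension zero. These pairs form a manifold $P_Q$.

**Lemma 3.** *The pieces of $G$ can be listed, possibly with repetitions, so that the $j$th piece $Q$ and the space $P_Q$ form $\sigma$-compact families in the parameter $G$. The vector space operations of the Lie algebras and the exponential maps are Borel in all variables.*

*Proof.* The sets $N_G(K)/K$ are closed in $\mathcal H$ and form a $\sigma$-compact family by (B1). Identify the Lie algebra with the set of one-parameter subgroups $X:\mathbb R\to N_G(K)/K$, inside the Polish space $C(\mathbb R,\mathcal H)$. The induced topology is its usual vector space topology. Membership can be tested at rational arguments, so these sets also form a $\sigma$-compact family.

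We have $\exp X=X(1)$, scalar multiplication is reparametrization, and
$$(X+X')(t)=\lim_n\big(X(t/n)X'(t/n)\big)^n.$$
So these operations are Borel. By (B1), linear independence, dimension and the property of being a basis are Borel too.

The identity component consists of the finite products of exponentials, so it forms a $\sigma$-compact family. Translating it by a Borel dense sequence in $G$, for each $K$ in the enumeration of Lemma 1, lists all pieces. ∎

A *window* is a finite sequence $F=(Q_1,\dots,Q_n)$ of pieces. Put
$$M_F=\bigcup_i(Q_i\cup L_{Q_i}),\qquad P_F=\prod_iP_{Q_i}.$$
Let $F'$ be a window of the same length, possibly in another group. An *isomorphism* $F\to F'$ is a homeomorphism $M_F\to M_{F'}$ that preserves $R$ and maps $Q_i$ onto $Q_i'$ and $L_{Q_i}$ onto $L_{Q_i'}$.

On $L_Q^3$ the relation $R$ is the graph of multiplication, and on $Q\times L_Q\times Q$ it is the graph of the action. So an isomorphism of windows restricts to Lie group isomorphisms, and it transports framed cosets.

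A finite tuple $p$ of framed cosets determines a window $F(p)$. Write $p\equiv q$ if some isomorphism $F(p)\to F(q)$ sends $p$ to $q$. **Such an isomorphism is unique.** Indeed, the bases determine it on the connected groups $L_{Q_i}$, and the base points then determine it on the $Q_i$.

**Lemma 4.** *There is a Borel map $(G,p)\mapsto t(p)\in[0,1]^{\mathbb N}$, continuous on each $P_F$, such that $t(p)=t(q)$ if and only if $p\equiv q$.*

*Proof.* Let $(C,e)\in P_Q$, with $e=(X_1,\dots,X_d)$. For $v\in\mathbb R^d$ put $e(v)=\exp\sum_jv_jX_j$. For a possibly empty word $w=(v^1,\dots,v^m)$ of vectors, put
$$e(w)=e(v^1)\cdots e(v^m),\qquad |w|=\sum_j\|v^j\|_2.$$
On each of $L_Q$ and $Q$, define
$$\rho(a,b)=\inf\{|w|:b=a\,e(w)\}.$$

On $L_Q$ this is left invariant, dominates the left invariant Riemannian distance making $e$ orthonormal, and satisfies $\rho(1,e(v))\le\|v\|_2$. So it is a complete compatible metric on $L_Q$, and therefore also on $Q$. Changing $e$ by a matrix $T$ changes $\rho$ by a factor of at most $\max(\|T\|,\|T^{-1}\|)$. The points $e(w)$ and $Ce(w)$, for rational words $w$, are dense in $L_Q$ and $Q$ respectively.

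An $n$-tuple $p$ thus gives $2n$ complete metric spaces $S_i$, each with an indexed countable dense set. Let $t(p)$ record a code for $n$ and the dimensions, together with the following numbers, truncated at $1$:

- the distances between indexed points of each $S_i$;
- the distance from each indexed pair in $S_i\times S_j$ to the equality relation in $S_i\times S_j$;
- the distance from each indexed triple in $S_i\times S_j\times S_k$ to $R\cap(S_i\times S_j\times S_k)$.

Products carry the sum metric, and distance to the empty set is $1$. These numbers are Borel by Lemma 3 and (B1), since they are defined by quantifying over words. They are continuous on $P_F$, since the indexed points vary continuously and the metrics vary by factors tending to $1$.

Clearly $p\equiv q$ implies $t(p)=t(q)$. Conversely, suppose $t(p)=t(q)$. Matching indexed points extends to surjective isometries $S_i\to S_i'$ of the truncated metrics. These preserve equality and $R$, because both relations are closed. So they glue to an isomorphism of windows. It matches the base points and all the points $e(v)$, and therefore sends $p$ to $q$. ∎

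For a piece $Q$, let $\operatorname{Aff}(Q)$ be the group of pairs $(\sigma,\alpha)$, where $\alpha\in\operatorname{Aut}(L_Q)$ and $\sigma:Q\to Q$ satisfies $\sigma(Ca)=\sigma(C)\alpha(a)$. The automorphism group of a connected Lie group is a closed subgroup of the general linear group of its Lie algebra. So $\operatorname{Aff}(Q)\cong L_Q\rtimes\operatorname{Aut}(L_Q)$ is a second countable Lie group. It acts continuously and freely on $P_Q$.

Given a tuple $p$ and a nonempty window $F=(Q_1,\dots,Q_n)$, let $\mathcal A(p,F)$ be the group of automorphisms of the concatenated window $F(p)^\frown F$ that fix $p$. It is a closed subgroup of a finite product of groups $\operatorname{Aff}(Q)$, and hence a second countable Lie group. Write $\mathcal A(p,F)^\circ$ for its identity component.

By Lemma 4, the fibres of the continuous map
$$P_F\ni b\longmapsto t(p^\frown b)$$
are exactly the $\mathcal A(p,F)$-orbits. These fibres are closed, hence locally compact. The open mapping theorem for transitive actions therefore gives:

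$$\text{Every }\mathcal A(p,F)^\circ\text{-orbit in }P_F\text{ is relatively open in its fibre.}\tag{1}$$

An automorphism of a window need not extend to $G$. We deal with this by a dimension argument. Let $\delta(p,F)$ be the dimension of the image of $\mathcal A(p,F)^\circ$ in $\operatorname{Aff}(Q_1)$. This image is a connected Lie subgroup, not necessarily closed. Call $F$ *stable over $p$* if $\delta(p,F)$ is least among all windows beginning with $Q_1$. Every piece begins some window that is stable over $p$.

**Lemma 5.** *Stability is a Borel condition. If $F$ is stable over $p$ and $\sigma\in\mathcal A(p,F)^\circ$, then some automorphism of $G$ fixes $p$ and agrees with $\sigma$ on $P_{Q_1}$.*

*Proof.* Choose $b\in P_F$ in a Borel way, and project its fibre to $P_{Q_1}$. The resulting sets form a $\sigma$-compact family. Each is an orbit of the image of $\mathcal A(p,F)$ in $\operatorname{Aff}(Q_1)$. By freeness, it is a continuous injective image of a second countable manifold of dimension $\delta(p,F)$. It is therefore a countable union of cubes of that dimension, and its covering dimension is $\delta(p,F)$. By (B2), $\delta$ is Borel. Since the windows have a Borel enumeration, stability is Borel.

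For the second assertion, extend $F=F_0$ to windows $F_1,F_2,\dots$ by appending all the pieces, one at a time. Put $\mathcal A_j=\mathcal A(p,F_j)^\circ$. Restriction gives continuous homomorphisms $\mathcal A_m\to\mathcal A_j$ for $m\ge j$.

For fixed $j$, the images form a decreasing sequence of connected Lie subgroups. Such subgroups are determined by their Lie algebras, so the sequence has an eventual value $\mathcal B_j$. Taking $m$ large for both $j$ and $j+1$ shows that $\mathcal B_{j+1}$ maps onto $\mathcal B_j$.

By stability, all the $\mathcal A_m$ have the same image in $\operatorname{Aff}(Q_1)$. So some $\sigma_0\in\mathcal B_0$ has the same image there as $\sigma$. Lift it successively to $\sigma_j\in\mathcal B_j$. The union of the $\sigma_j$ is a homeomorphism of $M(G)$ preserving $R$. Now apply Lemma 2. ∎

## 5. Proof of Theorem A

Write $(G,p)\cong(H,q)$ if some group isomorphism sends $p$ to $q$.

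**Proposition 6.** *There are Borel functions $s_k(G,p)$, $k\in\mathbb N$, whose values are framed cosets of $G$, with the following properties.*

1. *Every $P_Q$ contains some $s_k(G,p)$.*
2. *If $(G,p)\cong(H,q)$, then for every $k$ there are infinitely many $l$ such that*
$$(G,p^\frown s_k(G,p))\cong(H,q^\frown s_l(H,q)).$$

*Proof.* Fix a compatible metric $\partial$ on $[0,1]^{\mathbb N}$ and a countable dense subset $D$. Given $p$, a nonempty window $F$ and $u\in D$, define a continuous function on $P_F$ by
$$f_u(b)=\big(\partial(t(p^\frown b),u),\ t(p^\frown b)\big).$$
Order its values lexicographically. Let $P^*(p,F)$ be the set of points at which some $f_u$ has a local minimum, not necessarily strict. This definition is invariant under isomorphisms.

*The set $P^*(p,F)$ is nonempty.* The quotient map $P_F\to P_F/\mathcal A(p,F)$ is open. The quotient is Hausdorff, because $t$ induces a continuous injection on it. Take a point $b$ and a relatively compact open neighbourhood $O$ of $b$. The image $O'$ of $O$ is open and has compact closure.

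The boundary of $O'$ is compact, and $t$ does not take the value $t(p^\frown b)$ there. So for $u\in D$ close enough to $t(p^\frown b)$, the first coordinate of $f_u$ is larger everywhere on the boundary than at $b$. By minimizing one coordinate after another, $f_u$ attains a lexicographic minimum on $\overline{O'}$. It must do so in $O'$. A preimage in $O$ of such a point belongs to $P^*(p,F)$.

*Choosing countably many points.* Now let $O$ range over a fixed countable basis of the ambient Polish space of $P_F$. Let $\operatorname{Min}(O,u)$ be the set of points at which $f_u|_{O\cap P_F}$ attains a minimum. These countably many sets cover $P^*(p,F)$. Each is either empty or the intersection of $O$ with one fibre, so it is $\sigma$-compact.

Membership in $\operatorname{Min}(O,u)$ is Borel in all parameters by (B1), because
$$\{c\in O\cap P_F:f_u(c)<_{\rm lex}f_u(b)\}$$
is $\sigma$-compact. Choose, in a Borel way, a dense sequence in each nonempty $\operatorname{Min}(O,u)$. By (1), every point of $P^*(p,F)$ lies in the $\mathcal A(p,F)^\circ$-orbit of a chosen point.

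Let $(s_k(G,p))_k$ list, each infinitely often, the first coordinates of all chosen points, for all windows $F$ stable over $p$. This can be done in a Borel way by Lemma 5. Property 1 holds because every piece begins a stable window.

For property 2, let $\varphi:(G,p)\to(H,q)$ be an isomorphism. Write $s_k(G,p)=b_1$, where $b$ was chosen for the stable window $F$. Then $\varphi F$ is stable over $q$, and $\varphi b\in P^*(q,\varphi F)$. Hence some $\sigma\in\mathcal A(q,\varphi F)^\circ$ sends $\varphi b$ to a chosen point $c$. By Lemma 5, some automorphism $\psi$ of $H$ fixes $q$ and sends $\varphi b_1$ to $c_1$. Then $\psi\varphi$ is the required isomorphism, and $c_1$ is listed infinitely often. ∎

*Proof of Theorem A.* For $\nu\in\mathbb N^{<\mathbb N}$, define tuples recursively by
$$p^G_\varnothing=\varnothing,\qquad p^G_{\nu^\frown k}=(p^G_\nu)^\frown s_k(G,p^G_\nu).$$
Let $T(G)$ be the rooted tree $\mathbb N^{<\mathbb N}$ with the unary predicates
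$$\{\nu:t(p^G_\nu)_j<r\}\qquad(j\in\mathbb N,\ r\in\mathbb Q).$$
This is a countable structure in a fixed countable language, and it is a Borel function of $G$.

Suppose $G\cong H$. Whenever $(G,p^G_\nu)\cong(H,p^H_\mu)$, Proposition 6(2), applied in both directions, shows that the children of $\nu$ and of $\mu$ represent the same isomorphism classes, each infinitely often. So we can build, level by level, a tree automorphism $f$ with $(G,p^G_\nu)\cong(H,p^H_{f(\nu)})$ for all $\nu$. It is an isomorphism $T(G)\to T(H)$.

Conversely, let $f:T(G)\to T(H)$ be an isomorphism. Using Proposition 6(1) alternately in $G$ and in $H$, choose a branch whose framed cosets visit every piece of $G$, and such that those along its image visit every piece of $H$.

For each node $\nu$ on this branch, Lemma 4 gives an isomorphism of windows sending $p^G_\nu$ to $p^H_{f(\nu)}$. By uniqueness, these isomorphisms extend one another. Their union is a homeomorphism $M(G)\to M(H)$ preserving $R$. So $G\cong H$ by Lemma 2.

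This proves classifiability by countable structures. The reduction from $\mathsf{GI}$ holds already for discrete groups and for profinite groups [KNT, §4]. ∎

## 6. Proof of Theorem B

We use Melleray's theorem that linear isometry of separable real Banach spaces is Borel bireducible with $\mathsf E_{\rm grp}$ [Me]. We will reduce this relation to isomorphism of Roelcke precompact groups.

### 6.1. The groups

Let $Z$ be a nonempty complete separable metric space of diameter at most $1$. A *$Z$-space* is a metric space of diameter at most $1$ with a $1$-Lipschitz map $\pi$ to $Z$. Embeddings preserve both the metric and $\pi$. In constructions we allow pseudometrics and identify points at distance zero. Distance to the empty set is $1$.

Two $Z$-spaces with a common finite subspace $A$ have a *free amalgam* over $A$. It is the $Z$-space whose distances between the two sides are
$$d(x,y)=\min\Big(1,\ \min_{a\in A}\big(d(x,a)+d(a,y)\big)\Big).$$

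**Lemma 7.** *There is a complete separable $Z$-space $U$ such that, for all finite $Z$-spaces $A\subseteq B$, every embedding $A\to U$ extends to $B$. It is unique up to isomorphism, and every isomorphism between finite subspaces of $U$ extends to an automorphism.*

*Proof.* This is Urysohn's argument. A one-point extension of $A$ is described by a point $z\in Z$ and a function $f:A\to[0,1]$ satisfying
$$|f(a)-f(a')|\le d(a,a')\le f(a)+f(a'),\qquad d(\pi a,z)\le f(a).$$
Fix a countable dense set $Z_0\subseteq Z$. By successive free amalgamations, construct points $u_0,u_1,\dots$ so that, over each finite subset and for each $z\in Z_0$, a dense set of these functions $f$ is realized. Let $U$ be the completion.

Let $(f,z)$ be an extension of a finite set $A\subseteq U$. Define the *error* of a point $v$ to be the maximum of $d(\pi v,z)$ and the numbers $|d(v,a)-f(a)|$. Approximate $A$ within $\varepsilon$ by a finite set $A'\subseteq\{u_i\}$, and approximate $z$ within $\varepsilon$ by $z'\in Z_0$. Then
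$$f'(x)=\min\Big(1,\ \varepsilon+\min_{a\in A}\big(f(a)+d(a,x)\big)\Big)$$
defines an extension $(f',z')$ of $A'$. Approximately realizing it gives some $u_i$ with error at most $4\varepsilon$.

If $f(a)=0$ for some $a$, then $a$ realizes $(f,z)$. Otherwise, take $v$ with error $\eta<\min f$. If $\eta>0$, setting $f(v)=\eta$ defines an extension of $A\cup\{v\}$. So there is $v'$ with error at most $\eta/2$ and $d(v,v')\le2\eta$. Iterating gives a Cauchy sequence whose limit realizes $(f,z)$ exactly.

The remaining assertions follow by back and forth on countable dense sets. ∎

Let $\Gamma=\Gamma(Z)$ be the automorphism group of $U$, with the Polish topology of pointwise convergence. Up to isomorphism, it depends only on the isometry type of $Z$. Write $\Gamma_A$ for the pointwise stabilizer of $A\subseteq U$.

Free amalgamation and Lemma 7 show that, for finite $A,B,X\subseteq U$, there is $h\in\Gamma_A$ with
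$$d(x,hb)=\min\Big(1,\ \min_{a\in A}\big(d(x,a)+d(a,b)\big)\Big)\qquad(x\in X,\ b\in B).\tag{2}$$

**Lemma 8.** *The group $\Gamma$ is Roelcke precompact.*

*Proof.* Fix a finite tuple $\bar a$ and $\varepsilon>0$, and let $V=\{g:d(ga_i,a_i)\le\varepsilon\text{ for all }i\}$. The matrices $(d(a_i,ga_j))_{i,j}$ form a totally bounded set. So it suffices to show that $g\in VhV$ whenever the matrices of $g$ and $h$ differ entrywise by at most $\varepsilon$.

Put $\bar x=(\bar a,g\bar a)$ and $\bar y=(\bar a,h\bar a)$. Then $\pi x_i=\pi y_i$, and corresponding distances differ by at most $\varepsilon$. Hence disjoint copies of these tuples form a $Z$-space under
$$d(x_i,y_j)=\min\Big(1,\ \min_l\big(d(x_i,x_l)+\varepsilon+d(y_l,y_j)\big)\Big).$$
Realize this space in $U$ over $\bar y$. By Lemma 7, there is $k\in\Gamma$ with $d(kx_i,y_i)\le\varepsilon$ for all $i$. Thus $k\in V$ and $h^{-1}kg\in V$, so $g\in VhV$. ∎

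### 6.2. Recovering the points of $Z$

Call a group topology on $\Gamma$ *admissible* if it is contained in the Polish topology and is not indiscrete. It need not be Hausdorff.

For $z\in Z$, let $\tau_z$ be the topology of pointwise convergence on the fibre $\pi^{-1}(z)$. The group $\Gamma$ acts transitively on this fibre, which contains points at distance $1$. So $\tau_z$ is admissible.

**Proposition 9.** *Every admissible topology $\tau$ contains some $\tau_z$.*

*Proof.* Let $W$ range over the symmetric $\tau$-neighbourhoods of $1$. Say that a finite set $A\subseteq U$ *supports* $W$ if $\Gamma_A\subseteq W$. Every $W$ has a support. If $A$ supports $W$ and $g\in W$, then $gA$ supports $W^3$.

Suppose that $A$ and $B$ support $W$ and that $X$ is finite. Taking $C=hB$ with $h$ as in (2) gives a support $C$ of $W^3$ such that, for $x\in X$,
$$d(x,C)=\min\Big(1,\ \min_{a\in A}\big(d(x,a)+d(a,B)\big)\Big)\ \ge\ \max\big(d(x,A),d(x,B)\big).\tag{3}$$

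Define a $1$-Lipschitz function $s:U\to[0,1]$ by
$$s(x)=\inf_W\ \sup\{d(x,A):A\text{ supports }W\}.$$
Every $W$ contains the cube of a smaller neighbourhood. So induction on $|X|$, using (3), shows that for every $W$, finite $X$ and $\varepsilon>0$,
$$W\text{ has a support }A\text{ with }d(x,A)>s(x)-\varepsilon\text{ for all }x\in X.\tag{4}$$

*Step 1: $s$ is not identically $1$.* Suppose that it is, and fix $W$. By (4), $W$ has supports $A,B$ with $d(A,B)\ge1/2$. By (3) with $X=B$, the set $W^3$ has a support $C$ with $d(B,C)=1$.

Given $g\in\Gamma$, use (2) to choose $h\in\Gamma_B$ with $d(gB,hC)=1$. Since also $d(B,hC)=1$, some $k\in\Gamma_{hC}$ sends $gb$ to $b$ for every $b\in B$. Hence
$$g\in\Gamma_{hC}\Gamma_B\subseteq W^6.$$
So $W^6=\Gamma$ for every $W$. This makes $\tau$ indiscrete, a contradiction.

*Step 2: $s$ has a zero.* We claim that if $s(x)<r<1$ and $\varepsilon>0$, then some $y$ satisfies $d(x,y)<r$ and $s(y)<3\varepsilon$.

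We may assume $r<s(x)+\varepsilon$. Choose $W$ so that every support of $W^3$ has distance less than $r$ from $x$. By (4), choose supports $A$ and then $B$ of $W$ with
$$d(x,A)>s(x)-\varepsilon,\qquad d(a,B)>s(a)-\varepsilon\quad(a\in A).$$
By (3), some $y\in A$ satisfies $d(x,y)+d(y,B)<r$. Therefore $d(x,y)<r$ and
$$s(y)<r-s(x)+2\varepsilon<3\varepsilon.$$
This proves the claim.

Starting from Step 1 and iterating with summable values of $\varepsilon$, we obtain a Cauchy sequence along which $s$ tends to $0$. Its limit $x$ satisfies $s(x)=0$.

*Step 3: if $s(x)=0$, then $\tau\supseteq\tau_{\pi x}$.* Let $0<\varepsilon<1/2$. Choose $W$ so that every support of $W^3$ has distance less than $\varepsilon$ from $x$, and let $A$ support $W$. For $g\in W$, the set $g^{-1}A$ supports $W^3$, so $d(gx,A)<\varepsilon$.

By (2), choose $h$ fixing $x$ such that
$$d(a,ha')=\min\big(1,\ d(a,x)+d(x,a')\big)\qquad(a,a'\in A).$$
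Let $g\in W\cap hWh^{-1}$. There are $a,a'\in A$ with $d(gx,a)<\varepsilon$ and $d(gx,ha')<\varepsilon$. It follows that $d(a,x)<2\varepsilon$, and so $d(gx,x)<3\varepsilon$.

Thus $\{g:d(gx,x)<3\varepsilon\}$ is a $\tau$-neighbourhood of $1$. By conjugation, the same holds at every point in the fibre of $x$. ∎

### 6.3. Recovering the metric

For group topologies $\tau,\tau'$ on $\Gamma$, let $\ell(\tau,\tau')$ be the least $m\ge1$ such that $(VW)^m=\Gamma$ for every $\tau$-neighbourhood $V$ and every $\tau'$-neighbourhood $W$ of $1$. Put $\ell(\tau,\tau')=\infty$ if there is no such $m$.

**Lemma 10.** *We have $\ell(\tau_z,\tau_z)=\infty$. If $r=d(z,w)>0$, then*
$$\frac1{2r}\le\ell(\tau_z,\tau_w)\le\frac1{2r}+3.$$

*Proof.* For the lower bound we allow $r=0$. Choose points $a,b$ over $z,w$ with $d(a,b)=r$. Let $V$ and $W$ consist of the elements moving $a$ and $b$, respectively, by less than $\varepsilon$. Elements of $(VW)^m$ move $a$ by at most $m(2r+2\varepsilon)$, whereas some element of $\Gamma$ moves $a$ by $1$. Letting $\varepsilon\to0$ proves the lower bound and the first assertion.

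For the upper bound, let $V,W$ be given. Choose nonempty finite tuples $A$ over $z$ and $B$ over $w$ with $\Gamma_A\subseteq V$ and $\Gamma_B\subseteq W$. Note that $d(A,B)\ge r$. Put $n=\lceil1/(2r)\rceil+1$, and fix $g\in\Gamma$.

Arrange disjoint copies
$$A_0,B_0,A_1,B_1,\dots,B_{n-1},A_n$$
of these tuples in a cycle. Call the union of two consecutive copies a *block*. Give the blocks $(A_i,B_i)$ and $(A_{i+1},B_i)$ the structure of $(A,B)$. Give the closing block $(A_0,A_n)$ the structure of $(A,gA)$. Equip the union with the shortest-path pseudometric, truncated at $1$, where each step of a path lies in a block. The map $\pi$ is $1$-Lipschitz.

This does not shorten distances within a block. To see this, consider a path between two points of one block. Say that it *crosses* a block if it takes a step between the two halves of that block. If it crosses every other block, its length is at least $(2n-1)r\ge1$. Otherwise, it is a path in the linear chain obtained by omitting the cross distances of some other block. That chain is an iterated free amalgam, so it preserves distances in each of its blocks.

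Embed this finite $Z$-space in $U$ so that $A_0=A$ and $A_n=gA$. For $i<n$, choose $g_i,h_i\in\Gamma$ with
$$g_i(A,B)=(A_i,B_i),\qquad h_i(A,B)=(A_{i+1},B_i).$$
The elements $g_0$, $h_i^{-1}g_{i+1}$ and $h_{n-1}^{-1}g$ lie in $\Gamma_A$, and the elements $g_i^{-1}h_i$ lie in $\Gamma_B$. Therefore
$$g\in(\Gamma_A\Gamma_B)^n\Gamma_A\subseteq(VW)^{n+1}.$$
Since $n+1\le1/(2r)+3$, this proves the upper bound. ∎

For a separable real Banach space $E$, let $Z_E$ be $E$ with the metric $\min(1,\|x-y\|)$.

**Proposition 11.** *$\Gamma(Z_E)\cong\Gamma(Z_{E'})$ if and only if $E$ and $E'$ are linearly isometric.*

*Proof.* The implication from right to left follows from uniqueness in Lemma 7.

For the converse, note that $\tau_z\subseteq\tau_w$ implies $\ell(\tau_z,\tau_w)\ge\ell(\tau_z,\tau_z)=\infty$, and hence $z=w$. Together with Proposition 9, this shows that $z\mapsto\tau_z$ is a bijection from $Z$ onto the set of minimal admissible topologies.

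An isomorphism of the groups therefore induces a bijection $f:E\to E'$ preserving $\ell$. By Lemma 10,
$$\left|\frac1{d(z,w)}-\frac1{d(fz,fw)}\right|\le6\qquad(z\ne w).$$
So $\|z-w\|=r<1/7$ implies $\|fz-fw\|\le r/(1-6r)$.

For arbitrary $z,w$, divide the segment between them into $m$ equal parts. For large $m$ we obtain
$$\|fz-fw\|\le\frac{\|z-w\|}{1-6\|z-w\|/m}.$$
Letting $m\to\infty$, and arguing likewise for $f^{-1}$, shows that $f$ is a surjective isometry for the norms. By the Mazur–Ulam theorem, $f-f(0)$ is linear. ∎

### 6.4. The construction is Borel

Parametrize separable Banach spaces as closed subspaces of $C[0,1]$.

**Lemma 12.** *There is a Borel map assigning to $E$ a closed subgroup of $\mathbb G$ isomorphic to $\Gamma(Z_E)$.*

*Proof.* *The space.* In Lemma 7, take for $Z_0$ a Borel dense sequence in $E$. Use (B1) to choose dense sequences in the compact sets of functions $f$. With a fixed bookkeeping, $d(u_i,u_j)$ and $\pi(u_i)$ are then Borel functions of $E$.

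Represent points of $U$ by Cauchy sequences from $(u_i)$. At each approximation step in Lemma 7, take the first suitable $u_i$. Exact realization of one-point extensions is then a Borel operation. Hence so is the extension of a finite partial isomorphism to an automorphism by back and forth.

*A dense sequence in the group.* Given indices $j_0,\dots,j_m$ and a rational $\varepsilon>0$, consider the pseudometric $Z$-space structures on $\bar x\sqcup\bar y$ in which $\bar x$ copies $(u_0,\dots,u_m)$, the tuple $\bar y$ copies $(u_{j_0},\dots,u_{j_m})$, and $d(x_i,y_i)\le\varepsilon$ for all $i$.

These structures form a compact set of distance matrices, depending in a Borel way on $E$. The set is nonempty exactly when some $g\in\Gamma$ satisfies $d(gu_i,u_{j_i})\le\varepsilon$ for all $i\le m$. In that case, select a matrix by (B1), realize it over $(u_{j_i})_i$, and extend to obtain such a $g$. This yields a dense sequence $(g_k)$ in $\Gamma$, Borel in $E$.

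*The embedding in $\mathbb G$.* We use the Katětov–Uspenskij construction [U1]. Put $X_0=U$. Let $X_{n+1}\supseteq X_n$ be the space, with the supremum metric, of functions
$$x\longmapsto\min_i\big(r_i+d(a_i,x)\big)$$
on $X_n$, where $\bar a$ is a finite tuple in $X_n$ and $r_i+r_j\ge d(a_i,a_j)$ for all $i,j$. The completion of $\bigcup_nX_n$ is a Urysohn space. The canonical extension $g\mapsto g^*$ embeds $\operatorname{Iso}(U)$ topologically in its isometry group.

Using rational $r_i$ and previously listed points $a_i$ gives a dense sequence $(x_i)$ in this Urysohn space. The distance between two of the displayed functions is attained on the union of their defining tuples. So, by induction on $n$, the numbers $d(x_i,x_j)$ and $d(g_k^*x_i,x_j)$ are Borel in $E$.

Back and forth, again choosing first suitable indices, gives an isometry with the fixed Urysohn space that is Borel in $E$. Transporting the $g_k^*$ gives Borel maps $E\mapsto\gamma_k(E)\in\mathbb G$. They list a dense subset of a subgroup isomorphic to $\Gamma$, and this subgroup is closed because it is Polish. It meets an open set exactly when some $\gamma_k(E)$ lies in that set. So it is an Effros Borel function of $E$. ∎

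*Proof of Theorem B.* By Lemma 8, Proposition 11 and Lemma 12, linear isometry of separable Banach spaces Borel reduces to isomorphism of Roelcke precompact Polish groups. By [Me], so does $\mathsf E_{\rm grp}$. The reverse reduction is the theorem of Rosendal and Zielinski [RZ]. ∎
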